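\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{question*}{Question}
\newtheorem{claim}{Claim}

\def\K{\vec{K}}
\def\sm{\setminus}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Complete subdivisions in highly connected digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every strongly $(4t)^{425}$-connected digraph contains a subdivision of the complete digraph on $t$ vertices. Thus sufficiently high vertex-connectivity forces a subdivision of any prescribed digraph, which answers a question of Aboulker, Cohen, Havet, Lochet, Moura and Thomass\'e. Large in- and outdegree and large edge-connectivity are both known to be insufficient. As a consequence, for each $q$, every digraph of sufficiently high connectivity has a directed cycle of length divisible by $q$.
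\end{abstract}

\section{Introduction}

Digraphs are finite, walks, paths and cycles are directed, and \emph{disjoint} means vertex-disjoint. We write $\K_t$ for the \emph{complete digraph}, which has $t$ vertices and one edge $uv$ for each ordered pair of distinct vertices. A digraph is \emph{strongly $k$-connected} if it has more than $k$ vertices and remains strongly connected whenever fewer than $k$ vertices are deleted. For a vertex set $X$, let $N^+(X)$ be the set of vertices outside $X$ with an inneighbour in $X$, and let $N^-(X)$ be the set of those with an outneighbour in $X$.

A \emph{subdivision} of a digraph $F$ is obtained by replacing its edges by internally disjoint paths with the same ends and directions. The original vertices are the \emph{branch vertices}. If the paths are only required to be edge-disjoint, we get the weaker notion of an \emph{immersion}.

We are concerned with conditions which force a subdivision of $\K_t$, and hence of every small digraph. For undirected graphs, minimum degree of order $t^2$ is enough, by theorems of Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS}. For digraphs no degree condition suffices. Thomassen \cite{Th85} constructed digraphs of arbitrarily large in- and outdegree without even cycles, and these contain no subdivision of $\K_3$. Mader \cite{Ma} showed that large degrees do not even force an immersion of $\K_2^2$, the digraph obtained from $\K_2$ by doubling both edges.

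For immersions, DeVos, McDonald, Mohar and Scheide \cite{DMMS} found two ways around this obstacle. They showed that simple Eulerian digraphs of minimum degree $t(t-1)$ immerse $\K_t$, a bound made linear by Gir\~ao and Letzter \cite{GL}. They also deduced the following from Edmonds' theorem on disjoint arborescences.

\begin{theorem}[\cite{DMMS}]\label{thm:edge}
Every strongly $t(t-1)$-edge-connected digraph on at least $t$ vertices immerses $\K_t$.
\end{theorem}

Aboulker, Cohen, Havet, Lochet, Moura and Thomass\'e \cite[Problem 16]{ACH} asked whether connectivity also forces subdivisions. For edge-connectivity the answer is no: Gishboliner, Steiner and Szab\'o \cite{GSS} found digraphs of arbitrarily high edge-connectivity with no subdivision of $\K_4$. They left open the other half of the problem.

\begin{question*}[\cite{ACH}]
Is there, for every digraph $F$, an integer $k$ such that every strongly $k$-connected digraph contains a subdivision of $F$?
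\end{question*}

In a highly connected undirected graph one can choose the branch vertices first and join them afterwards. This fails for digraphs, since Thomassen \cite{Th91} showed that no amount of connectivity guarantees two disjoint paths with prescribed ends. The directed grid theorem of Kawarabayashi and Kreutzer \cite{KK} gives a positive answer when $F$ is a cylindrical wall, but walls are planar and have maximum degree three. Complete subdivisions have been found in dense digraphs by K\"uhn, Osthus and Young \cite{KOY}, and in tournaments of large outdegree by Gir\~ao, Popielarz and Snyder \cite{GPS}. Our main result answers the question in general, with a polynomial bound.

\begin{theorem}\label{thm:main}
For every $t\ge 2$, every strongly $(4t)^{425}$-connected digraph contains a subdivision of $\K_t$.
\end{theorem}

If $F$ has $n$ vertices and $e$ edges, possibly including loops and parallel edges, then subdividing each edge once gives a subdigraph of $\K_{n+e}$. So Theorem~\ref{thm:main} applies to every $F$, and in particular to $\K_2^2$.

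Let $\kappa(t)$ be the least positive integer such that every strongly $\kappa(t)$-connected digraph contains a subdivision of $\K_t$. Together with a standard example, our theorem gives
\[ t^2/4\le \kappa(t)\le (4t)^{425}. \]
We have not tried to optimize the exponent, and it would be interesting to know whether $\kappa(t)$ is quadratic.

Thomassen \cite{Th92} proved that every strongly $3$-connected digraph has an even cycle. Theorem~\ref{thm:main} gives a statement of this kind for every modulus. The short deduction is in an appendix.

\begin{corollary}\label{cor:cycles}
For every $q\ge2$, every strongly $(4\lceil 2q\ln q\rceil)^{425}$-connected digraph has a cycle of length divisible by $q$.
\end{corollary}

Section~\ref{sec:ex} contains the lower bound on $\kappa(t)$, and the next three sections prove Theorem~\ref{thm:main}. In Section~\ref{sec:walks} we show that either random walks can be made to spread exponentially fast, or there is a structure, called a junction, in which several sources send paths to many common targets. Disjoint return paths from the targets to the sources would complete a subdivision. In Section~\ref{sec:sep} we show that if such paths do not exist, then there is a small separation with two very large sides, and all but boundedly many vertices of the separator lie in the junction. In Section~\ref{sec:proof} we find a part of the digraph in which this cannot happen.

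Several ingredients have precedents. Growing neighbourhoods until they meet is the basis of \cite{KS} and \cite{GL}. Steiner \cite{St} finds a dense spot in a regular digraph and then closes cycles through it by Menger's theorem in the whole digraph. The sampling step in Lemma~\ref{lem:exposed} is Maurey's empirical method. Lemma~\ref{lem:merge} is a variant of Pym's linkage theorem, proved by stable matchings as in Diestel and Thomassen \cite{DT}.

\section{An example}\label{sec:ex}

The usual example for undirected graphs also works for digraphs.

\begin{observation}
For every $t\ge2$ we have $\kappa(t)\ge t^2/4$.
\end{observation}

\begin{proof}
Replace each edge of $K_{k,k}$ by two oppositely directed edges. The result is strongly $k$-connected. Suppose it contains a subdivision of $\K_t$ with $a$ branch vertices on one side. At least $a(a-1)+(t-a)(t-a-1)\ge t^2/2-t$ of its paths join two vertices on the same side, and each of these has an internal vertex. Hence $2k\ge t^2/2$.
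\end{proof}

\section{Random walks}\label{sec:walks}

From here to the end of Section~\ref{sec:proof} we fix $t\ge 2$ and put
\[ s=4t,\qquad m=s^2,\qquad k=s^{425}. \]
We suppose, for a contradiction, that $D$ is a strongly $k$-connected digraph with vertex set $V$ which contains no subdivision of $\K_t$. We may assume that $D$ has no loops or parallel edges, and every vertex has at least $k$ inneighbours and $k$ outneighbours. Reversing all edges preserves these assumptions. So each definition and lemma has a mirror image, which we indicate by the word \emph{reverse}.

The \emph{norm} of a random subset $A$ of $V$ is
\[ \|A\|=\Big(\sum_{v\in V}\PP(v\in A)^2\Big)^{1/2}. \]
The following facts are immediate from the Cauchy--Schwarz and triangle inequalities.

\begin{observation}\label{obs:norm}
Let $A$ and $B$ be random subsets of $V$.
\begin{enumerate}[nosep]
\item If $A$ and $B$ are independent, they meet with probability at most $\|A\|\,\|B\|$. In particular, $A$ meets a fixed set $F$ with probability at most $\sqrt{|F|}\,\|A\|$.
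\item $\|A\cup B\|\le\|A\|+\|B\|$, and a mixture of random sets of norm at most $c$ has norm at most $c$.
\item Conditioning on an event of probability $p$ multiplies the norm by at most $1/p$.
\end{enumerate}
\end{observation}

For a walk $P=v_0v_1\dots v_\ell$ let $P^\circ=\{v_1,\dots,v_\ell\}$. The norm of a random walk $P$ is $\|P^\circ\|$. Set
\[ \lambda=1+1/s,\qquad b_i=s^{-30}\lambda^{-i},\qquad \eta=s^{-13},\qquad \rho=s^{-9}. \]
Since $\lambda^s\ge2$, we have $b_i\le 2^{-i/s}$.

Let $v\in U\subseteq V$ and $n\ge1$. A \emph{$(U,n)$-spray} from $v$ is a random walk $v_0v_1\dots v_\ell$, with any distribution, such that
\begin{itemize}[nosep]
\item $v_0=v$, $1\le\ell\le n$, and $v_0,\dots,v_{\ell-1}\in U$;
\item $\ell=n$ or $v_\ell\notin U$;
\item for every $i\ge1$ and $w\in V$, the walk is at $w$ at time $i$ with probability at most $b_i$.
\end{itemize}

\begin{observation}\label{obs:spray}
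A $(U,n)$-spray has norm at most $\eta$. If it lies inside a set $X\subseteq U$ with probability at least $1/2$, then $|X|\ge 1/(2b_n)$.
\end{observation}

\begin{proof}
The position at time $i$ has norm at most $\sqrt{b_i}$, and $\sum_{i\ge1}\sqrt{b_i}=s^{-15}/(\sqrt\lambda-1)\le 3s^{-14}\le\eta$. For the second statement, note that an outcome which lies inside $U$ has length $n$.
\end{proof}

A \emph{junction of length $n$ in $U$} consists of distinct vertices $a_1,\dots,a_s\in U$, its \emph{sources}, and a random tuple of walks $(P_1,\dots,P_s)$ such that
\begin{itemize}[nosep]
\item $P_j$ starts at $a_j$, has length between $1$ and $n$, and has all its vertices in $U$ except possibly the last;
\item in every outcome the $s$ walks end at the same vertex, the \emph{root};
\item the random set $C=P_1^\circ\cup\dots\cup P_s^\circ$ has norm at most $\rho$.
\end{itemize}
An outcome of $C$, together with its root, is a \emph{column}. A column has at most $sn$ vertices, and all of them except possibly the root are in $U$. We call $U$ \emph{$n$-free} if it has no junction and no reverse junction of length $n$. This property passes to subsets of $U$ and to smaller values of $n$.

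The next observation is the only place where a subdivision is assembled.

\begin{observation}\label{obs:assemble}
No junction has columns $C_1,\dots,C_q$ and paths $R_1,\dots,R_q$ with the following properties.
\begin{enumerate}[nosep]
\item The sets $C_j\cup V(R_j)$ are pairwise disjoint and contain no source.
\item Each $R_j$ is assigned to a source, and runs from the root of $C_j$ to an inneighbour of that source.
\item There are $t$ sources which are each assigned at least $t-1$ paths.
\end{enumerate}
\end{observation}

\begin{proof}
Suppose otherwise. For each ordered pair $(a,a')$ of distinct vertices among these $t$ sources, choose a different index $j$ such that $R_j$ is assigned to $a'$. There is a walk from $a$ through $C_j$ to its root, and then along $R_j$ to $a'$. It contains a path from $a$ to $a'$ with interior in $C_j\cup V(R_j)$. These paths form a subdivision of $\K_t$.
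\end{proof}

\begin{lemma}\label{lem:base}
The set $V$ is $s^{420}$-free.
\end{lemma}

\begin{proof}
By symmetry it suffices to exclude a junction of length $s^{420}$. Sample $q=t(t-1)$ columns of such a junction independently. The probability that two of them meet, or that one contains a source, is at most $q^2\rho^2+qs\rho<1$. Fix an outcome in which neither happens, and let $\Gamma$ consist of these columns and the sources. Then $|\Gamma|\le s^{423}$.

For each of $t$ sources choose $t-1$ inneighbours outside $\Gamma$, so that all $q$ chosen vertices are distinct. Deleting all vertices of $\Gamma$ other than the roots leaves a strongly $q$-connected digraph. By Menger's theorem it has $q$ disjoint paths from the roots to the chosen vertices. This contradicts Observation~\ref{obs:assemble}.
\end{proof}

We now show that walks spread in the absence of junctions.

\begin{lemma}\label{lem:spray}
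If $U$ has no junction of length $n$, then there is a $(U,n)$-spray from every vertex of $U$.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=1$, step to a uniformly random outneighbour. Let $n\ge2$ and $v\in U$. For each outneighbour $u$ of $v$, let $Q_u$ be a $(U,n-1)$-spray from $u$ if $u\in U$, and the walk of length zero at $u$ otherwise. Let $Q$ be $Q_u$ for a uniformly random outneighbour $u$.

For $i=1,\dots,n-1$ in turn, we declare certain pairs $(i,w)$ to be \emph{heavy}, and \emph{kill} a walk at the first time $i$ when it is at a vertex $w$ with $(i,w)$ heavy. Let $p_u(i,w)$ be the probability that $Q_u$ is at $w$ at time $i$ and was not killed earlier, and let $p(i,w)$ be its average over $u$. The pair $(i,w)$ is heavy if $p(i,w)>b_{i+2}$.

Suppose first that $Q$ is never killed with probability at least $1/\lambda$, and condition on this event. Then $Q$ starts at any given vertex with probability at most $\lambda/k\le b_1$. It is at any given vertex at time $i\ge1$ with probability at most $\lambda b_{i+2}=b_{i+1}$. So adding $v$ at the beginning gives a $(U,n)$-spray from $v$.

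We may therefore assume that $\sum p(i,w)>1/(s+1)$, where this sum and those below run over the heavy pairs. For outneighbours $u_1,\dots,u_s$ of $v$ put
\[ g(i,w)=b_i\prod_{j=1}^s\frac{p_{u_j}(i,w)}{b_i},\qquad \omega=\sum g(i,w). \]
Each factor in the product is at most $1$. Hence $g(i,w)\le p_{u_j}(i,w)$ for every $j$, and $\omega\le1$. If the $u_j$ are chosen independently and uniformly, then
\[ \mathbb{E}\,\omega=\sum p(i,w)\Big(\frac{p(i,w)}{b_i}\Big)^{s-1}\ge\frac{\lambda^{-2(s-1)}}{s+1}\ge\frac1{9s}. \]
Two of the $u_j$ coincide with probability at most $s^2/k<1/(90s)$. So we can fix distinct $u_1,\dots,u_s$ with $\omega\ge1/(10s)$. They lie in $U$, since $\omega>0$.

Choose a heavy pair $(i,w)$ with probability $g(i,w)/\omega$. For each $j$, let $P_j$ be the walk $Q_{u_j}$, conditioned on being killed at $(i,w)$ and stopped there. All these walks end at $w$. Since $g\le p_{u_j}$, every vertex $z$ satisfies $\PP(z\in P_j^\circ)\le \PP(z\in Q_{u_j}^\circ)/\omega$. Thus the union of the sets $P_j^\circ$ has norm at most $10s^2\eta\le\rho$. We have found a junction of length $n$ in $U$, a contradiction.
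\end{proof}

Whenever an $n$-free set $U$ is under consideration, we fix a $(U,n)$-spray and a reverse $(U,n)$-spray from each of its vertices. For $H\subseteq V$, let $\Ex(H)$ be the set of vertices of $U$ whose spray or reverse spray meets $H$ with probability at least $1/8$. We count the initial vertex here, so $H\cap U\subseteq\Ex(H)$. The next lemma says that a small set can obstruct only few vertices.

\begin{lemma}\label{lem:exposed}
Let $U$ be $n$-free, and let $y$ be an integer with $s^{28}\le y\le n/s$. If $|H|\le2^y$, then $|\Ex(H)|\le2^{y^3}$.
\end{lemma}

\begin{proof}
Put $d=sy$ and $R=s^{26}d$. Consider a vertex $v\in U\sm H$ whose spray meets $H$ with probability at least $1/8$. The probability that it meets $H$ after time $d$ is at most
\[ |H|\sum_{i>d}b_i=|H|\,s^{-29}\lambda^{-d}\le 1/16. \]
So it meets $H$ by time $d$ with probability at least $1/16$. Condition on this event and stop the walk at its first vertex in $H$. The resulting walk has norm at most $16\eta$ and length at most $d$.

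Take $R$ independent samples $P_{v,1},\dots,P_{v,R}$ of this walk, and let $\hat p(w)$ be the fraction of indices $i$ with $w\in P_{v,i}^\circ$. Computing variances gives
\[ \mathbb{E}\sum_w\hat p(w)^2\le(16\eta)^2+d/R=257\eta^2. \]
Hence we can fix the samples so that $P_{v,i}$, for a uniformly random index $i$, has norm at most $17\eta$.

Associate with $v$ the sequence of last vertices of $P_{v,1},\dots,P_{v,R}$. Suppose that $s$ vertices had the same sequence. Using the same random index for all of them would give walks with a common end, and a random column of norm at most $17s\eta\le\rho$. This would be a junction of length $d\le n$ in $U$. So there are at most $s|H|^R$ vertices $v$ as above. The same holds for reverse sprays, and therefore
\[ |\Ex(H)|\le 2^y+2s\cdot2^{s^{27}y^2}\le2^{y^3}. \qedhere \]
\end{proof}

\section{Finding a separation}\label{sec:sep}

A \emph{separation} is a partition $(S,Y,T)$ of $V$ with no edge from $S$ to $T$. Since a junction cannot be completed to a subdivision, Menger's theorem separates its roots from its sources. We need both sides of this separation to be very large. For this we first lead paths from the roots to vertices whose sprays avoid the chosen columns, using the following lemma to join two families of paths.

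\begin{lemma}\label{lem:merge}
Let $\mathcal P$ and $\mathcal Q$ each be a family of disjoint paths, and suppose that every path of $\mathcal Q$ starts at the last vertex of a path of $\mathcal P$. Then there are at least $|\mathcal Q|/2$ disjoint paths, each consisting of an initial segment of a path of $\mathcal P$ followed by a final segment of a path of $\mathcal Q$.
\end{lemma}

\begin{proof}
Form a bipartite multigraph with sides $\mathcal P$ and $\mathcal Q$, in which $P$ and $Q$ are joined by one edge for each common vertex. Let each $P$ prefer its earlier vertices and each $Q$ its later ones. By the theorem of Gale and Shapley \cite{GS}, whose proof allows parallel edges, there is a stable matching $N$. That is, every edge outside $N$ has an end which is matched by an edge it prefers.

For each $v\in N$, with ends $P$ and $Q$, take $P$ up to $v$ followed by $Q$ from $v$. Suppose $w$ lies both on the initial segment chosen for $v$ and on the final segment chosen for $v'$. Neither end of the edge $w$ prefers its matching edge to $w$, so $w\in N$ and $w=v=v'$. Thus we have $|N|$ disjoint paths. The first vertices of the paths of $\mathcal Q$ form a matching of size $|\mathcal Q|$, and each of its edges has an end covered by $N$. Hence $|N|\ge|\mathcal Q|/2$.
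\end{proof}

In what follows $x\ge s^{28}$ is an integer, and we write
\begin{equation}\label{eq:par}
n=x^{15},\qquad L=x^{61},\qquad M=2^{x^{13}}.
\end{equation}
Then $b_n\le2^{-x^{14}}$, so $1/(2b_n)\ge M$. Also, Lemma~\ref{lem:exposed} applies to $n$-free sets with $y=x$, $2x$ or $3x$.

\begin{lemma}\label{lem:sep}
Let $U$ be $n$-free, let $Z\subseteq V$ satisfy $|Z|\le2^{2x}$, and let $G\subseteq U\sm\Ex(Z)$ satisfy $|G|>k$. Let $A^+$ be the set of vertices reachable from $G$ in $D-Z$, and $A^-$ the set of vertices from which $G$ is reachable in $D-Z$. If $G$ is not $x^{60}$-free, then there is a separation $(S,Y,T)$ such that
\begin{enumerate}[nosep]
\item $|Y|\le L$ and $|Y\sm G|\le2m$;
\item each of $S\cap A^+$ and $T\cap A^-$ has at least $M$ vertices or is not contained in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is symmetric under reversing all edges, so we may assume that $G$ has a junction of length $x^{60}$.

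For each vertex $r\in V$, use Menger's theorem to fix a \emph{fan} of $k$ paths from $r$ to $G\sm\{r\}$ which share only $r$ and have no internal vertex in $G$. A \emph{probe for $r$} is the following random walk: choose one of the $k$ ends of this fan uniformly, and take its spray conditioned on avoiding $Z$. The condition has probability at least $7/8$, since $G$ is disjoint from $\Ex(Z)$. So the vertex set of a probe, including its first vertex, has norm at most $k^{-1/2}+2\eta\le\rho$.

Let $h=6m$. Sample columns $C_1,\dots,C_h$ independently, with roots $r_1,\dots,r_h$. Given these, sample $h$ probes for each $r_j$, all independently, and call $C_j$ their \emph{owner}. Let $\Gamma$ consist of the columns and the sources. Then $|\Gamma|\le hsx^{60}+s\le L/2$, and every vertex of $\Gamma$ other than a root lies in $G$.

\setcounter{claim}{0}
\begin{claim}
With positive probability the following all hold.
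\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item The columns and probes are pairwise disjoint, except that a probe may meet its owner in vertices other than the root. None of them contains a source.
\item No probe ends in $\Ex(\Gamma\cup Z)$.
\item For each source, its reverse spray visits a column after time $0$ with probability at most $1/8$.
\end{enumerate}
\end{claim}

There are $h+h^2\le42s^4$ sampled sets. Two probes with the same owner are independent given its root. Any other two of the sets are independent, unless they are a probe and its owner. By Observation~\ref{obs:norm}, (i) fails with probability at most $(42s^4)^2\rho^2+42s^4(s+1)\rho<1/10$.

For (ii), condition on the columns. Since $|\Gamma\cup Z|\le2^{3x}$, Lemma~\ref{lem:exposed} gives $|\Ex(\Gamma\cup Z)|\le2^{27x^3}$. A probe which ends in $U$ has length $n$, so it ends at a given vertex of $U$ with probability at most $2b_n$. Hence (ii) fails with probability at most $2h^2b_n2^{27x^3}<1/10$.

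For a fixed source, the probability in (iii) has expectation at most $h\rho\eta$ over the choice of the columns. By Markov's inequality, (iii) fails with probability at most $8sh\rho\eta<1/10$. This proves the claim, and we fix an outcome satisfying (i)--(iii).

\begin{claim}
After renumbering the columns, there are disjoint paths $Q_1,\dots,Q_m$ such that $Q_j$ runs from $r_j$ to the last vertex of a probe, contains no source, and is disjoint from $C_i$ for all $i\le m$ with $i\ne j$.
\end{claim}

Let $X$ be the set of first vertices of the $h^2$ probes, and let $D_0$ be the union of the corresponding $h^2$ fan paths. A set of fewer than $h$ vertices misses some root, and also misses one of the $h$ fan paths from that root. By Menger's theorem, $D_0$ has a family $\mathcal P$ of $h$ disjoint paths from the roots to $X$, each meeting $X$ only at its end. Every root starts one of them. The only vertices of $D_0$ in $G$ are roots and vertices of $X$, so the interiors of these paths avoid $\Gamma$.

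Each path of $\mathcal P$ ends at the start of a probe. Inside that probe choose a path from its first vertex to its last, and let $\mathcal Q$ be the family of these paths. Lemma~\ref{lem:merge} gives $3m$ disjoint paths, each from a root to the last vertex of a probe. Apart from its first vertex, such a path meets $\Gamma$ only in the owner of that probe. So it contains no source, and it meets at most one column other than the one in which it starts.

Call two of these $3m$ paths adjacent if one meets the column in which the other starts. The resulting graph has an orientation with all outdegrees at most one, so it is $3$-colourable. A largest colour class proves the claim.

\medskip

Let $u_j$ be the last vertex of $Q_j$. A probe starts in $G$ and avoids $Z$, so $u_j\in A^+$. Moreover $u_j\notin\Gamma$: it is not a root by (i), and all other vertices of $\Gamma$ lie in $\Ex(\Gamma\cup Z)$, so (ii) applies.

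Let $\Gamma'$ consist of $C_1,\dots,C_m$ and the sources. Form $D'$ from $D-\Gamma'$ by adding $s$ \emph{copies} of each source $a$. A copy has no outneighbours, and its inneighbours are those of $a$ outside $\Gamma'$. There are $s^2=m$ copies in all.

\begin{claim}
In $D'$ there are no $m$ disjoint paths from $\{u_1,\dots,u_m\}$ to the copies.
\end{claim}

Suppose there are. Delete their last vertices and apply Lemma~\ref{lem:merge}, with $Q_1,\dots,Q_m$ as the first family. We obtain $m/2=8t^2$ disjoint paths, each from a root to an inneighbour of a source. None contains a source, and the path starting at $r_j$ avoids $C_i$ for all $i\le m$ with $i\ne j$. Assign each path to the source at whose copy its final segment was directed. Each of the $4t$ sources is assigned at most $4t$ paths. If fewer than $t$ sources were assigned at least $t-1$ paths, the total would be less than $t\cdot4t+4t\cdot t=8t^2$. So Observation~\ref{obs:assemble} is contradicted, and the claim holds.

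\medskip

By Menger's theorem, a set $F'$ of fewer than $m$ vertices meets all paths in $D'$ from $\{u_1,\dots,u_m\}$ to the copies. It misses some $u=u_j$, and some copy of a source $a$. Put $F=F'\cap V$ and $Y=(\Gamma'\cup F)\sm\{a\}$. Then $D-Y$ has no path from $u$ to $a$. Let $S$ be the set of vertices reachable from $u$ in $D-Y$, and let $T=V\sm(S\cup Y)$. This is a separation with $u\in S$ and $a\in T$. We have $|Y|\le L$, and $Y\sm G\subseteq\{r_1,\dots,r_m\}\cup F$, which gives property 1.

For property 2, suppose that $S\cap A^+\subseteq U$. Then $u\in U$. By (ii), the spray from $u$ meets $\Gamma\cup Z$ with probability less than $1/8$. It meets $F$ with probability at most $\sqrt m\,\eta<1/8$. So it lies inside $S\cap A^+$ with probability at least $1/2$, and Observation~\ref{obs:spray} gives $|S\cap A^+|\ge M$.

Finally, suppose that $T\cap A^-\subseteq U$, and consider the reverse spray from $a$. It meets $Z$ with probability less than $1/8$, since $a\in G$. By (iii), it meets a column with probability at most $1/8$. It meets $F$ or another source with probability at most $\sqrt{m+s}\,\eta<1/8$. When none of this happens, all its vertices can reach $a$ in $D-(Y\cup Z)$, so it lies inside $T\cap A^-$. Hence $|T\cap A^-|\ge M$.
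\end{proof}

\section{A polynomial bound}\label{sec:proof}

We are now ready to reach a contradiction. Lemma~\ref{lem:sep} produces separators with at most $2m$ vertices outside any suitable set. We will shrink such a set $2m+1$ times, each time forcing one more vertex of every relevant separator to lie outside it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For an integer $x\ge s^{28}$, call $U\subseteq V$ an \emph{$x$-region} if
\begin{itemize}[nosep]
\item $|N^+(U)|\le2^x$ or $|N^-(U)|\le2^x$;
\item $|U|>2^{x^3}$;
\item $U$ is $x^{15}$-free.
\end{itemize}
The set $V$ is an $s^{28}$-region. Indeed, the first condition is trivial, the third is Lemma~\ref{lem:base}, and the second follows from Lemma~\ref{lem:spray} and Observation~\ref{obs:spray}.

As $V$ is finite, there is a largest $x$ for which an $x$-region exists. Let $U$ be an $x$-region with as few vertices as possible, and let $n,L,M$ be as in \eqref{eq:par}. After reversing all edges if necessary, we may assume that $|N^+(U)|\le2^x$. By Lemma~\ref{lem:exposed}, some vertex of $U$ lies outside $\Ex(N^+(U))$. Its spray stays in $U$ with probability at least $7/8$, so $|U|\ge M$.

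For $W\subseteq U$, let $\varphi(W)$ be the minimum of $|Y\sm W|$ over all separations $(S,Y,T)$ satisfying
\begin{equation}\label{eq:phi}
|Y|\le L,\qquad T\not\subseteq U,\qquad |S\cap W|\ge M.
\end{equation}
If there is no such separation, let $\varphi(W)=\infty$. Note that $\varphi(W')\ge\varphi(W)$ whenever $W'\subseteq W$.

\setcounter{claim}{0}
\begin{claim}\label{cl:upper}
If $W\subseteq U$, $|W|\ge M$ and $|N^+(W)|\le2^{2x}$, then $\varphi(W)\le2m$.
\end{claim}

Let $Z=N^+(W)$ and $G=W\sm\Ex(Z)$. By Lemma~\ref{lem:exposed}, $|\Ex(Z)|\le2^{8x^3}$. Hence
\[ |N^+(G)|\le2^{2x}+2^{8x^3}\le2^{x^4}\qquad\text{and}\qquad |G|\ge M-2^{8x^3}>2^{x^{12}}>k. \]
There is no $x^4$-region, so $G$ is not $x^{60}$-free. Let $(S,Y,T)$ be the separation given by Lemma~\ref{lem:sep}. A walk which starts in $G$ and avoids $Z$ stays in $W$. Thus $A^+\subseteq W\subseteq U$, and so $|S\cap W|\ge M$.

Suppose that $T\subseteq U$. Then $|T|\ge M$, the set $T$ is $n$-free, and $|N^-(T)|\le|Y|\le2^x$. So $T$ is an $x$-region. It misses $S\cap W$, contradicting the minimality of $U$. Therefore \eqref{eq:phi} holds, and $\varphi(W)\le|Y\sm G|\le2m$, as claimed.

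\begin{claim}\label{cl:step}
Let $0\le j\le2m$, and let $W\subseteq U$ satisfy $|W|\ge M$ and $\varphi(W)\ge j$. Then there is $W'\subseteq W$ with $|W'|\ge M$, $|N^+(W')|\le L\,|N^+(W)|$ and $\varphi(W')\ge j+1$.
\end{claim}

Write $Z=N^+(W)$. By passing to a subset as long as possible, we may assume that
\begin{equation}\label{eq:min}
\text{no proper subset $W_0$ of $W$ has $|W_0|\ge M$ and $N^+(W_0)\subseteq Z$.}
\end{equation}
Choose sets $B_z$ with $z\in B_z\subseteq W\cup\{z\}$, one for each $z\in Z$, so that
\begin{enumerate}[label=(\alph*),nosep]
\item every vertex of $B_z$ has a path to $z$ inside $B_z$;
\item at most $L$ vertices of $B_z$ have an inneighbour in $W\sm B_z$;
\item the set $W'=W\sm\bigcup_{z\in Z}B_z$ has at least $M$ vertices;
\end{enumerate}
and, subject to this, $\sum_z|B_z|$ is maximum. The choice $B_z=\{z\}$ shows that such sets exist. Every vertex of $N^+(W')$ lies in some $B_z$ and is counted in (b), so $|N^+(W')|\le L|Z|$.

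Suppose that $\varphi(W')\le j$, and let $(S,Y,T)$ be a separation which witnesses this. It also satisfies \eqref{eq:phi} for $W$, so
\[ j\le|Y\sm W|\le|Y\sm W'|\le j. \]
It follows that $Y\cap W\subseteq W'$.

We first find a vertex $z\in Z\cap T$. The sets $S\cap W$ and $T\sm W$ are nonempty, and $|Y\sm W|<k$. So $D-(Y\sm W)$ has a path from $S\cap W$ to $T\sm W$. Let $z$ be its first vertex in $T\sm W$. The preceding vertex is not in $S$, in $Y\sm W$ or in $T\sm W$, so it is in $W$. Hence $z\in Z$.

The set $B_z$ is disjoint from $Y$, because $z\in T$ and $Y\cap W\subseteq W'$. By (a), this gives $B_z\subseteq T$. Next, some vertex $w\in W\sm B_z$ has an outneighbour in $B_z$. This is clear if $B_z=\{z\}$, and otherwise it follows from \eqref{eq:min} applied to $W\sm B_z$. Since $B_z\subseteq T$, we have $w\notin S$.

Let $B'$ be the set of vertices which have a path to $z$ inside $(W\cup\{z\})\sm S$. It contains $B_z\cup\{w\}$ and satisfies (a). If a vertex of $B'$ has an inneighbour in $W\sm B'$, then that inneighbour is in $S$, so the vertex is in $Y$. Thus $B'$ satisfies (b). Finally, $B'$ is disjoint from $S\cap W'$, which has at least $M$ vertices, so replacing $B_z$ by $B'$ preserves (c). This contradicts the maximality of $\sum_z|B_z|$ and proves the claim.

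\medskip

Starting from $U$, apply Claim~\ref{cl:step} for $j=0,1,\dots,2m$ in turn. We obtain a set $W\subseteq U$ with $|W|\ge M$ and $\varphi(W)\ge2m+1$. Since $x\ge s^{28}$, it satisfies
\[ |N^+(W)|\le2^xL^{2m+1}=2^x\,x^{61(2s^2+1)}\le2^{2x}. \]
This contradicts Claim~\ref{cl:upper} and completes the proof.
\end{proof}

\section*{Appendix}

For the corollary on cycle lengths we use the following result.

\begin{lemma}[Alon and Krivelevich {\cite[Lemma 3.1]{AK}}]\label{lem:AK}
Let $q\ge2$ and $t=\lceil2q\ln q\rceil$. For every assignment of integer weights to the edges of $\K_t$, some cycle has total weight divisible by $q$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
By Theorem~\ref{thm:main}, the digraph contains a subdivision of $\K_t$ with $t=\lceil2q\ln q\rceil$. Give each edge of $\K_t$ the length of the corresponding path as its weight. The cycle given by Lemma~\ref{lem:AK} corresponds to a cycle of the subdivision whose length is divisible by $q$.
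\end{proof}

\end{document}
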